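\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}{Problem}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cL}{\mathcal L}

\title{On the flow at Mach number one past a finite wedge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct the flow with sonic free stream past a finite wedge for the two dimensional steady irrotational Euler equations, with no small disturbance approximation. The flow fills the unbounded region ahead of the limiting characteristic. It has no shock and no limit line, its sonic curve is smooth and reaches infinity, and it obeys the far field law of Frankl and Guderley. For air, every wedge is admitted, including the flat plate normal to the stream. The proof uses angle variables as coordinates. A convexity property of the Legendre potential fixes the signs of the characteristic derivatives, and these signs allow a global return to the physical plane.
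\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Flight at exactly the speed of sound is the borderline case of compressible aerodynamics, and the finite wedge is its standard example. The expected picture is described in the books of Guderley \cite{Gud} and of Cole and Cook \cite{CC}. The gas arrives with sonic speed, comes to rest at the nose, regains sonic speed at the shoulder, and expands around the shoulder in a centered wave. A sonic curve runs from the shoulder to infinity. The first characteristics of the centered wave end on this curve and act back on the subsonic flow. The \emph{limiting characteristic} separates them from those which do not. The transonic problem is to find the flow ahead of the limiting characteristic.

Frankl \cite{Fr} and Guderley \cite{Gud} found the singular solution of the Tricomi equation that should govern the far field. It predicts a sonic curve of the form $x\sim y^{4/5}$. Guderley and Yoshihara \cite{GY} used it to compute the flow past a thin wedge in the small disturbance approximation. Other hodograph solutions and simplified models were given in \cite{MP,HM}, and measurements in \cite{LB}. A hodograph solution is a flow only if its map to the physical plane is one-to-one; in particular, limit lines must be excluded. We know of no existence proof of this kind for the exact equations, for any wedge angle.

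The existence theory for neighboring regimes does not reach this case. Subsonic flows past profiles \cite{Bers} and their sonic limits \cite{CDSW} stop at the critical Mach number. The theory of shocks on wedges \cite{Chen}, including the recent work of Lai \cite{Lai} on sonic shocks, requires a supersonic free stream. Smooth transonic flows are known in de Laval nozzles \cite{WX} and in annuli \cite{WXY}. On the supersonic side of a sonic curve, solutions were built in \cite{ZZ,HL1,QWZ}. Hu and Li \cite{HL} obtained a supersonic-sonic patch, together with its sonic curve, from a velocity distribution prescribed on a streamline. For the wedge, neither the sonic curve nor the velocity on any curve is known in advance.

In this paper we solve the wedge problem for the system
\begin{align}\label{1.1}
\operatorname{div}(\rho\mathbf u)=0,\qquad \operatorname{curl}\mathbf u=0,\qquad c^2=\rho^{\gamma-1}=1+\kappa(1-q^2).
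\end{align}
Here $\mathbf u=q(\cos\theta,\sin\theta)$ is the velocity, $\rho$ the density, $c$ the sound speed, $M=q/c$, and $\kappa=(\gamma-1)/2$. The sonic state is $q=\rho=1$. By symmetry we work in $y\ge0$. The face of the wedge joins the nose $O=(0,0)$ to the shoulder $P=(\cos\theta_0,\sin\theta_0)$.

We start from the idea of Hu and Li \cite{HL}. When the angle variables serve as coordinates, the reciprocals of the characteristic derivatives solve a linear system that keeps them positive up to the sonic line, and their positivity makes the change of coordinates invertible. In \cite{HL} the signs come from the data. Our main difficulty is that they must come from the subsonic flow, which is coupled to the supersonic one and is singular in the hodograph plane. The maximum principle of Agmon, Nirenberg and Protter \cite{ANP} is the natural tool, but for the stream function in air its hypothesis fails beyond a half-angle of about $21^\circ$. We apply it to the Legendre potential, for which it holds up to $90^\circ$. A nodal domain argument then gives a convexity inequality for this potential, and a Volterra equation along the characteristics converts that inequality into the required signs.

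\begin{theorem}\label{thm0}
Let $\gamma=7/5$ and $0<\theta_0\le\pi/2$, or let $1<\gamma\le5/3$ and $0<\theta_0\le\pi/4$. There exist a curve $\Gamma$ from $P$ to infinity and a solution of \eqref{1.1} in the region $\mathcal D\subset\{y>0\}$ bounded by the negative $x$-axis, $OP$ and $\Gamma$, with the following properties.
\begin{enumerate}
\item The velocity is $C^\infty$ in $\overline{\mathcal D}\setminus\{O,P\}$ and tangent to the axis and to $OP$. It tends to $0$ at $O$ and to $(1,0)$ at infinity, and it has a centered expansion at $P$.
\item The sonic set is one smooth curve from $P$ to infinity, along which $\theta$ decreases strictly from $\theta_0$ to $0$. The flow is supersonic exactly between this curve and $\Gamma$, and $\Gamma$ is the limiting characteristic.
\item At infinity, $q-1=O((|x|+y^{4/5})^{-1/2})$ and $\theta=O((|x|+y^{4/5})^{-3/4})$. The ratio $x/y^{4/5}$ tends to a number $\lambda>0$ along the sonic curve, and to $\frac54(\frac43)^{3/5}\lambda$ along $\Gamma$.
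\end{enumerate}
\end{theorem}

\begin{remark}
The proof works whenever the three explicit inequalities \eqref{H12}--\eqref{H3} hold. The flow is unique in the class described in Problem \ref{p1}. We claim no uniqueness among general weak solutions, and we do not construct the flow behind $\Gamma$, which depends on the afterbody and may contain shocks.
\end{remark}

Section \ref{s2} formulates the problem in the angle variables and restates the theorem. Section \ref{s3} solves the resulting linear problem and determines the signs of the characteristic derivatives. Section \ref{s4} returns to the physical plane and proves uniqueness.

\section{The problem in angle variables and the main result}\label{s2}

\subsection{The hodograph equations}

Put $\mathbf e=(\cos\theta,\sin\theta)$, $\mathbf n=(-\sin\theta,\cos\theta)$ and
\[
t=\theta_0-\theta,\qquad s=\int_q^1\frac{dq}{\rho q},\qquad K(s)=\rho^2(1-M^2).
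\]
Then $q_s=-\rho q$, $\rho_s=\rho^2M^2$, $q_{ss}=Kq$ and $K_s(0)=\gamma+1$. The classical Legendre potential $Y$ satisfies
\begin{align}\label{2.1}
\cL Y:=Y_{ss}+KY_{tt}=0,
\end{align}
and gives the position by
\begin{align}\label{2.2}
(x,y)=P+S\mathbf e+N\mathbf n,\qquad S=\frac{Y_s}{\rho q},\qquad N=\frac{Y_t}{q}.
\end{align}
For any solution of \eqref{2.1}, the forms $d\varphi=q\,\mathbf e\cdot d(x,y)$ and $d\psi=\rho q\,\mathbf n\cdot d(x,y)$ are closed, and
\begin{gather}
\psi_t=\rho q(N_t-S),\quad \psi_s=\rho qN_s,\quad \varphi_t=\rho^{-2}\psi_s,\quad \varphi_s=(M^2-1)\psi_t,\label{2.3}\\
J:=\frac{\pa(x,y)}{\pa(t,s)}=\frac{\psi_s^2+K\psi_t^2}{\rho^3q^2}.\label{2.4}
\end{gather}
Hence the inverse of \eqref{2.2} solves \eqref{1.1} whenever \eqref{2.2} is a diffeomorphism.

For $s<0$ let $\omega=\arcsin(1/M)$ be the Mach angle, and set $\beta=\cot\omega$ and $k=\rho\beta$. The Prandtl--Meyer angle and the characteristic coordinates are
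\[
\mu=\int_s^0k\,ds=\int_0^\beta\frac{\beta^2\,d\beta}{M^2(1+\kappa M^2)},\qquad a=t-\mu,\qquad b=t+\mu .
\]
For $v=\sqrt k\,Y$, equation \eqref{2.1} reads
\begin{align}\label{2.5}
4v_{ab}=-\frac{(\sqrt k)_{\mu\mu}}{\sqrt k}\,v .
\end{align}
Set $U=\varphi_a$ and $V=\varphi_b$. From \eqref{2.3} and \eqref{2.4} we get
\begin{gather}
U_b=V_a=g(U-V),\qquad g=\frac14\Big(\ln\frac\beta\rho\Big)_\mu=\frac{(1+\kappa)M^4}{4\beta^3}>0,\label{2.6}\\
\psi_a=\frac{\rho U}\beta,\qquad \psi_b=-\frac{\rho V}\beta,\qquad J=\frac{4\rho UV}{q^2},\label{2.7}\\
(x,y)_a=R\big(\cos(\theta+\omega),\sin(\theta+\omega)\big),\qquad R=\frac{U}{q\cos\omega}.\label{2.8}
\end{gather}
Up to positive factors, $U$ and $V$ are the reciprocal variables of \cite{HL}.

\subsection{The boundary value problem and the main result}

The hodograph domain is $\Omega=\Sigma\cup I\cup\Delta$, where
\[
\Sigma=(0,\theta_0)\times(0,\infty),\qquad I=(0,\theta_0)\times\{0\},\qquad \Delta=\{0<a<b<\theta_0\}.
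\]
The sides $t=0$ and $t=\theta_0$ of $\Sigma$ are called the \emph{face} and the \emph{axis}, or together the \emph{walls}. The nose is at $s=\infty$. The sides $a=0$ and $b=\theta_0$ of $\Delta$ represent the shoulder and the limiting characteristic. The corners are $A=(\theta_0,0)$, which represents the free stream, and $B=(0,0)$.

Let $\sigma(s)$ be the smooth increasing function with $\sigma\sigma_s^2=K$. Thus $\sigma_s(0)=(\gamma+1)^{1/3}$ and $\mu=\frac23(-\sigma)^{3/2}$. Let $\eta=\eta(\theta,\sigma)$ be the largest real root of
\[
\eta^3+3\sigma\eta=3\theta,\qquad\text{and put}\quad D=\eta^2+\sigma .
\]
On $\overline\Omega\setminus\{A\}$ we have $\eta^2+4\sigma\ge0$, with equality exactly on $b=\theta_0$. So $D>0$ and $\eta$ is smooth there.

\begin{problem}\label{p1}
Find a solution $Y$ of \eqref{2.1}, smooth in $\Omega$ and up to the walls, for which \eqref{2.2} extends continuously to $\overline\Omega\setminus\{A\}$ and has the following properties: $N=0$ on the face; $y=0$ on the axis; $(x,y)=P$ on $a=0$; $(x,y)\to O$ as $s\to\infty$; and, for some $C_*>0$,
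\begin{align}\label{2.9}
x=C_*(\gamma+1)^{1/3}\,\frac{\eta^2-\sigma}{D^3}+o(D^{-2}),\qquad y=\frac{2C_*\eta}{D^3}\,(1+o(1))\qquad\text{at }A .
\end{align}
\end{problem}

Formula \eqref{2.9} is the Frankl--Guderley far field in its known algebraic form. Define
\[
F=q\sqrt{\rho\beta},\qquad \Xi=gF\sin\omega=\frac{(1+\kappa)F}{4\cos^3\omega},
\]
regarded as functions of $\mu$. We assume that $0<\theta_0\le\pi/2$, that $\mu$ reaches $\theta_0/2$ at a finite Mach number, and that for $0<\mu\le\hat\mu\le\theta_0/2$,
\begin{gather}
(\sqrt k)_{\mu\mu}\le0,\qquad 2+\mu k_\mu/k>0,\label{H12}\\
\cos\phi-\cot(\theta_0-2\mu)\sin\phi\le\frac{\Xi(\hat\mu)}{F(\mu)},\qquad \phi:=\hat\mu+\omega(\hat\mu)-\mu .\label{H3}
\end{gather}
Condition \eqref{H3} is void when $\mu=\theta_0/2$. Note that $\mu+\omega<\pi/2$ in this range, because $\mu<\arctan\beta$ for $\beta\le1$ and $\omega<\pi/4$ for $\beta>1$.

\begin{theorem}\label{thm1}
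Under these assumptions Problem \ref{p1} has a solution, unique up to an additive constant. The map \eqref{2.2} is a diffeomorphism of $\Omega$ onto a region $\mathcal D$, and its inverse has all the properties listed in Theorem \ref{thm0}.
\end{theorem}

\subsection{The admissible angles}

The next lemma reduces Theorem \ref{thm0} to Theorem \ref{thm1}.

\begin{lemma}\label{lem0}
Conditions \eqref{H12} and \eqref{H3} hold in both cases of Theorem \ref{thm0}.
\end{lemma}

\begin{proof}
Write $X=M^2$ and $\vartheta=\mu+\omega$. Since $X_\mu=2X(1+\kappa X)/\beta$, we find
\[
\frac{k_\mu}k=\frac{X(2-(1-\kappa)X)}{\beta^3}\ge-(1-\kappa)\beta,\qquad \frac{(\sqrt k)_{\mu\mu}}{\sqrt k}=\frac{X\,\Pi}{4\beta^6},
\]
where
\[
\Pi=X(X-2)(X-4)-8+\kappa X\big[-4X^2+10X-16+\kappa X(3X-8)\big].
\]
Also, $\vartheta$ decreases up to $X=2/(1-\kappa)$ and increases afterwards. For fixed $M$, both $\mu$ and $\vartheta$ decrease in $\kappa$.

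\textbf{Case 1. $\kappa\le1/3$ and $\theta_0\le\pi/4$.} For $\kappa=1/3$ we have $\mu=2\arctan(\beta/2)-\arctan\beta$, which exceeds $\pi/8$ at $X=4.5$, and $\min\vartheta>51^\circ$. So for $\kappa\le1/3$ only $X\le4.5$ occurs, and $\vartheta>\theta_0$. In this range $X(X-2)(X-4)<8$, the bracket in $\Pi$ is at most $-3X^2+10X-16<0$, and $\mu\beta<1$. This gives \eqref{H12}. Since $\phi>\theta_0-2\mu$, the left side of \eqref{H3} is negative.

\textbf{Case 2. $\kappa=1/5$.} It suffices to take $\theta_0=\pi/2$. Now
\[
\mu=\sqrt6\arctan\frac\beta{\sqrt6}-\arctan\beta,\qquad F^2=X\beta\Big(\frac6{5+X}\Big)^{7/2},
\]
and $\mu\le\pi/4$ implies $M<2.8$. Hence
\[
\Pi=0.32X^3-4.32X^2+4.8X-8\le-1.8X^2+4.8X-8<0
\]
and $0.8\mu\beta<1.7$, which gives \eqref{H12}.

The minimum of $\vartheta$, at $X=2.5$, exceeds $53.5^\circ$. So $\cos\vartheta<0.595$ and $\tan\vartheta>4/3$, and the left side of \eqref{H3} is
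\[
\frac{\cos(\vartheta(\hat\mu)+\mu)}{\cos2\mu}\le\Theta(\mu)\cos\vartheta(\hat\mu),\qquad
\Theta=\frac1{\cos\mu+\sin\mu}-\frac{\sin\mu}{3\cos2\mu}.
\]
It remains to check that $F\Theta\le0.96$ and $\Xi\ge0.96\cos\vartheta$. The function $\Theta$ decreases from $1$. The derivatives of $F$ and $\Xi$ have the signs of $-2X^2+10X-5$ and $-2X^2+7X-20$. Thus $\Xi$ decreases, while $F$ increases until $X=(5+\sqrt{15})/2$, where it has its maximum $1.298\ldots<1.3$. The formulas above give these bounds:
\[
\begin{array}{c|ccc}
M&1.28&1.42&1.58\\\hline
F\le&0.959&1.085&1.184\\
\Theta\le&0.882&0.810&0.730
\end{array}
\qquad
\begin{array}{c|cccc}
M&2.1&2.35&2.6&2.8\\\hline
\Xi\ge&0.572&0.519&0.473&0.440\\
\cos\vartheta\le&0.537&0.490&0.438&
\end{array}
\]
Both inequalities now follow by monotonicity on the intervals cut out by the tabulated values of $M$.
\end{proof}

\section{Solutions in the hodograph plane}\label{s3}

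Near a corner $(t_*,0)$ we put $\varrho=|t-t_*|+|s|^{3/2}$. We write $w=O_*(\varrho^\nu)$ if $\pa_t^j\pa_s^iw=O(\varrho^{\nu-j-2i/3})$ for all $i,j$. A function $H$ has \emph{degree} $\nu$ if $H(dt,d^{2/3}\sigma)=d^\nu H(t,\sigma)$. Some constructions depend on a large integer $n$. In them, ``sufficiently smooth'' and $O_*$ refer to a number of derivatives that tends to infinity with $n$.

We use the classical expansion of Langer and Olver \cite[Ch.~11]{Olver} in the following form. The substitution $w=\sigma_s^{-1/2}\tilde w$ gives $\cL w=\sigma_s^{3/2}(\tilde w_{\sigma\sigma}+\sigma\tilde w_{tt}-Q\tilde w)$ with $Q=Q(\sigma)$ smooth. Put $\mathsf A_0=1$ and $\mathsf B_0=0$, and define smooth functions of $\sigma$ by
\[
2\sigma\mathsf B_j'+\mathsf B_j=\mathsf A_{j-1}''-Q\mathsf A_{j-1},\qquad 2\mathsf A_j'=Q\mathsf B_j-\mathsf B_j'' .
\]
Suppose that $H_0,\dots,H_n$ solve the Tricomi equation $H_{\sigma\sigma}+\sigma H_{tt}=0$ and $\pa_t^2H_j=H_{j-1}$. Set
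\begin{align}\label{3.1}
\mathcal P=\Big(\frac{\sigma_s(0)}{\sigma_s}\Big)^{1/2}\sum_{j=0}^n\big(\mathsf A_jH_j+\mathsf B_j\pa_\sigma H_j\big).
\end{align}
Then the terms of $\cL\mathcal P$ telescope, and $\cL\mathcal P$ is $H_n$ times a smooth function of $s$.

\subsection{The supersonic triangle}

A solution of \eqref{2.1} in $\Delta$ is called \emph{retarded} if it remains a distribution solution when extended by zero to $a<0$. By \eqref{2.5}, a solution that tends to zero on $a=0$ is retarded.

A retarded solution is determined by its trace on $s=0$. Indeed, convolution in $t$ with a test function supported in $t>0$ makes it smooth. If the trace is zero, we integrate
\begin{align}\label{3.2}
(k^2w_t^2+w_s^2)_t=2(w_tw_s)_s-2w_t\cL w
\end{align}
over $\Delta\cap\{b<b_0\}$ and find that $w_a=0$ on $b=b_0$. Below, $*$ denotes convolution in $t$.

\begin{lemma}\label{lem1}
There is a retarded solution $G$ with trace $\delta(t)$ such that:
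\begin{enumerate}
\item $G$ is smooth in $\overline\Delta\cap\{a>0\}$, and $\sup_s\int|G|\,dt<\infty$. Locally uniformly in $\mu>0$, the function $a^{5/6}G$ has a positive limit as $a\to0$ and has bounded $\mu$-derivatives at fixed $a$.
\item $G_s(\cdot,0)=dL/dt$, where $L=0$ for $t<0$ and $L=c_0t^{-2/3}+O_*(1)$ for $t>0$, with $c_0>0$.
\item $G\ge0$ in $\Delta$. On $(0,\theta_0)$ we have $L'\le0$ and $L_1(t):=\int_0^tL>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step I. Smooth sources.} Fix $s_0<0$ with $\mu(s_0)>\theta_0/2$. Let $f(t,s)$ and $f_0(t)$ be sufficiently smooth and compactly supported, vanishing for $a<0$ and for $t<0$ respectively. Consider
\begin{align}\label{3.3}
\cL r=f\quad(s_0<s<0),\qquad r(\cdot,0)=f_0,\qquad r(\cdot,s_0)=0 .
\end{align}
Reduce to $f_0=0$ and take the Laplace transform in $t$, with $\operatorname{Re}p\ge1$. Multiplying by $\overline{p\hat r}$ gives
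\[
\operatorname{Re}p\,\big(|p|^2\|k\hat r\|^2+\|\hat r_s\|^2\big)\le|p|\,\|\hat f\|\,\|\hat r\|.
\]
So the two-point problem for $\hat r$ is solvable, with $\|\hat r\|_{H^1}\le C|p|\,\|\hat f\|$. Thus \eqref{3.3} has a sufficiently smooth solution vanishing for $t<0$. By \eqref{3.2} it vanishes for $a<0$.

\textbf{Step II. Construction.} The Tricomi equation has the solution $E_0=C\mu^{2/3}(t^2-\mu^2)^{-5/6}1_{t>\mu}$, normalized by $\int E_0\,dt=1$. Put $E_\nu=E_0*t_+^{\nu-1}/\Gamma(\nu)$. On $\sigma=0$, the functions $E_\nu$ and $\pa_\sigma E_\nu$ equal $t_+^{\nu-1}/\Gamma(\nu)$ and a positive multiple of $t_+^{\nu-5/3}/\Gamma(\nu-2/3)$. For $\mu>0$, $E_\nu$ is $a_+^{\nu-5/6}$ times a smooth function.

Let $\mathcal P_\nu$ be \eqref{3.1} with $H_j=E_{\nu+2j}$. Its trace is that of $E_\nu$ plus a combination of those of $E_{\nu+2i/3}$, $i\ge1$. Hence $\mathcal P_0$ plus a suitable finite combination of the $\mathcal P_{2i/3}$ has trace $\delta$ and solves \eqref{2.1}, both up to sufficiently smooth errors. Step I removes these errors for $t\le\theta_0+1$. By uniqueness, the result does not depend on $n$ in $\Delta$. This proves (1) and (2).

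\textbf{Step III. Positivity.} We follow \cite{ANP}. Let $w$ be a smooth solution in $\overline\Delta$, nonnegative on $I$, such that $v=\sqrt k\,w$ is nondecreasing in $b$ along $a=0$. We claim that $w\ge0$.

The function $\bar v=\sqrt k\,(t+\eps)$ solves \eqref{2.5}. By \eqref{H12}, $\bar v_b>0$ on $a=0$ for small $\eps>0$. If $v/\bar v$ has a negative minimum $-m$, then $\tilde v=v+m\bar v\ge0$ vanishes at a point with $0<a<b$, and $\tilde v_b\le0$ there. But $\tilde v_b>0$ on $a=0$, and $\tilde v_{ab}\ge0$ by \eqref{H12}. This contradiction proves the claim.

Take $w=G*f$ with $0\le f\in C_c^\infty(0,\infty)$ to get $G\ge0$. As $G=0$ on $I$, it follows that $L'\le0$. Next take $w=t-G*f$ and let $f$ increase to $t_+$. This gives $G*t_+\le t$ in $\Delta$, with equality on $I$. Hence $L_1=\pa_s(G*t_+)|_{s=0}\ge0$. Since $L_1$ is concave and not identically zero, it is positive on $(0,\theta_0)$.
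\end{proof}

The retarded solution with trace $f$ is $G*f$. Its $s$-derivative on $I$ is
\begin{align}\label{3.4}
\Lambda f(t):=(L*f)'(t)=L(t)f(t)-\int_0^tL'(t-\tau)\big(f(t)-f(\tau)\big)\,d\tau .
\end{align}
It therefore suffices to study
\begin{align}\label{3.5}
\cL w=0\ \text{ in }\Sigma,\qquad w_s=\Lambda w\ \text{ on }I,
\end{align}
with traces integrable near $t=0$. A solution of \eqref{3.5} that is smooth up to $I$ is always extended to $\Delta$ as $G*w(\cdot,0)$. The Cauchy data match on $I$, so the extension is smooth in $\Omega$.

\subsection{The subsonic strip}

We need a maximum principle on nodal domains. Its proof is a version of Kato's inequality.

\begin{lemma}\label{lem2}
Let $w\in C^2(\overline\Sigma\setminus\{A,B\})$ solve \eqref{3.5}, with $w\le0$ on the walls and $w\to0$ as $s\to\infty$. Let $\mathcal E$ be a union of components of $\{w>0\}\subset\Sigma\cup I$. Assume that:
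\begin{enumerate}
\item if $(t,0)\in\mathcal E$, $\tau<t$ and $w(\tau,0)>0$, then $(\tau,0)\in\mathcal E$;
\item at each corner, either $w1_{\mathcal E}\to0$, or $|w|+\varrho^{2/3}|w_s|\le C\varrho^{-1/6}$ on $\mathcal E$.
\end{enumerate}
Then $\mathcal E$ is empty.
\end{lemma}

\begin{proof}
Let $\Psi$ be smooth and convex, with $\Psi=0$ on $(-\infty,\eps]$ and $\Psi'=1$ on $[2\eps,\infty)$. Put $v=\Psi(w)1_{\mathcal E}$ and $m(s)=\int_0^{\theta_0}(\theta_0-t)v\,dt$. We have $\cL v\ge0$, and $v$ vanishes near the open walls. So $m''\ge0$. Since $m=0$ for large $s$, we get $m'\le0$.

By \eqref{3.4}, (1), the convexity of $\Psi$ and $L'\le0$, we have $v_s\ge\Lambda v-2\eps|L|$ on $I$. Assumption (2) allows us to let $s\to0$, and so
\[
0\ge m'(0)\ge\int_0^{\theta_0}(\theta_0-t)\Lambda v\,dt-C\eps=\int_0^{\theta_0}v(t,0)L_1(\theta_0-t)\,dt-C\eps .
\]
Letting $\eps\to0$ shows that $\mathcal E$ does not meet $I$. Then $m(0)=0$, and hence $m\equiv0$ for every $\eps$.
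\end{proof}

Let $\mathcal H$ be the completion of $C_c^\infty(\Sigma\cup I)$ in the norm $\|w\|_{\mathcal H}^2=\iint(w_s^2+Kw_t^2)$.

\begin{lemma}\label{lem3}
Let $f$ and $e$ be sufficiently smooth on $\overline\Sigma$ and $\overline I$, with $f=0$ for large $s$. Then there is $w\in\mathcal H$ with $-\cL w=f$ and $\Lambda w-w_s=e$. It is sufficiently smooth away from the corners, and $w=O_*(\varrho^{-1/6})$ at both corners. As $s\to\infty$, $w$ and its derivatives are $O(q^{3/2})$.
\end{lemma}

\begin{proof}
Extend functions by zero in $t$ and take the Fourier transform. The one dimensional trace inequality on $0<s<|\xi|^{-2/3}$ shows that the trace maps $\mathcal H$ into $H^{1/3}(\mathbb R)$. Cut off $L$ beyond $\theta_0$. By Lemma \ref{lem1}(2), $\Lambda$ is a pseudodifferential operator whose symbol is $c_0\Gamma(1/3)(i\xi)^{2/3}$ modulo order zero. Therefore
\begin{align}\label{3.6}
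\langle\Lambda h,h\rangle\ge-C\|h\|_{H^{-2/3}}^2 .
\end{align}
The form $\iint(w_sv_s+Kw_tv_t)+\langle\Lambda w,v\rangle$ is thus bounded on $\mathcal H$ and coercive modulo a compact form. If every weak solution has the stated regularity, Lemma \ref{lem2} gives uniqueness, and the Fredholm alternative gives existence.

Away from $s=0$ the regularity is elliptic. Near a point of $I$, take a cutoff $\chi$ that is independent of $s$ for small $s$, and a larger cutoff $\tilde\chi$. The trace of $(1-\tilde\chi)w$ contributes only a smooth term to $e$ on the support of $\chi$. Let $v$ be a difference quotient of $\tilde\chi w$ in $t$. Testing its equation with $\chi^2v$ gives
\[
\|\chi v\|_{\mathcal H}^2+\langle\Lambda\chi v,\chi v\rangle\le\iint(\chi_s^2+K\chi_t^2)v^2+\langle[\Lambda,\chi]v,\chi v\rangle+C\|\chi v\|_{\mathcal H}.
\]
Here $\chi_s^2\le CK$, and $[\Lambda,\chi]$ has order $-1/3$. Moreover $\iint Kv^2$ and $\|v(\cdot,0)\|_{H^{-2/3}}^2$ are at most $C\|\tilde\chi w\|_{\mathcal H}^2$. With \eqref{3.6} we obtain $\chi w_t\in\mathcal H$. Iteration bounds the higher $t$-derivatives, and the equation bounds the $s$-derivatives.

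At a corner consider $d^{1/6}w(t_*+dt,d^{2/3}s)$ for small $d$. Its energy and the $L^6$ norm of its trace are bounded uniformly in $d$. The rescaled coefficient $d^{-2/3}K(d^{2/3}s)$, the kernel $d^{2/3}L(dt)$ and the sources also obey uniform bounds. So the estimates just proved are uniform near $\varrho=1$, which means that $w=O_*(\varrho^{-1/6})$.

Finally, let $s\to\infty$. Then $w\to0$, $K\to\rho_0^2$ and $q\simeq e^{-\rho_0s}$, where $\rho_0$ is the stagnation density. Since $\theta_0\le\pi/2$, the function $e^{-3\rho_0s/2}\cos\frac74(t-\frac{\theta_0}2)$ is a positive supersolution for large $s$. This gives the decay.
\end{proof}

\subsection{Singular solutions}

Differentiating the cubic gives $\eta_\theta=1/D$ and $\eta_\sigma=-\eta/D$. Hence $\eta_{\sigma\sigma}+\sigma\eta_{\theta\theta}=0$ and
\begin{align}\label{3.7}
-\pa_\theta^2\eta=\frac{2\eta}{D^3},\qquad \pa_\sigma\pa_\theta\eta=\frac{\eta^2-\sigma}{D^3},\qquad -\pa_\theta^4\eta=\frac{40\eta(2\eta^2-\sigma)}{D^7}.
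\end{align}
The other two roots solve the same equation, and so does their difference. Thus $\tilde\eta=(\eta(t,\sigma)^2+4\sigma)^{1/2}$ solves the Tricomi equation. It vanishes on $a=0$, and we extend it by zero to $\{\sigma<0,\ a<0\}$. For $\sigma\ge0$, the derivative $\tilde\eta_t=\eta/(D\tilde\eta)$, with $\eta$ and $D$ evaluated at $(t,\sigma)$, is odd in $t$ and positive for $t>0$.

\begin{lemma}\label{lem4}
Problem \eqref{3.5} has solutions $\zeta_1,\zeta_2,\zeta_B$ that are smooth away from the corners, vanish on the walls, decay as in Lemma \ref{lem3}, and satisfy
\[
\begin{array}{l|ll}
&\text{at $A$, in }\overline\Omega&\text{at $B$, in }\overline\Sigma\\\hline
\zeta_1&-\pa_\theta^2\eta+O_*(\varrho^{-1})&O_*(\varrho^{-1/6})\\
\zeta_2&-\pa_\theta^4\eta+O_*(\varrho^{-3})&O_*(\varrho^{-1/6})\\
\zeta_B&O_*(\varrho^{-1/6})&\tilde\eta_t+O_*(\varrho^{-1/6}).
\end{array}
\]
Moreover $\zeta_1,\zeta_B\ge0$, and their $t$-derivatives are positive on the face.
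\end{lemma}

\begin{proof}
Let $H$ be a Tricomi solution of degree $\nu>0$, and put
\[
H^\flat=\frac{tH_\sigma-\frac23\sigma^2H_t}{\nu+1/3},\qquad H^\sharp=\frac{tH+\frac23\sigma H^\flat}{\nu+1}.
\]
By Euler's relation, $H^\sharp$ is a solution of degree $\nu+1$ with $H^\sharp_t=H$. This operation reverses parity in $t$ and does not enlarge supports. Apply it to $\tilde\eta$, and to $\eta$ with $\theta$ in place of $t$. Each of the three leading terms then starts a sequence $H_0,\dots,H_n$ as in \eqref{3.1}, vanishing on the adjacent wall, with $H_n$ sufficiently smooth.

Multiply $\mathcal P$ by a cutoff that vanishes near the opposite wall and for large $s$. For the corner $A$, the cutoff is one near $A$ and has small support. For the corner $B$, it is one near the whole characteristic $a=0$. Call the product $\mathcal P$ again. Then $\cL\mathcal P$ is sufficiently smooth on $\overline\Omega$.

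Extend $f=\cL\mathcal P$ beyond $\Delta$ and solve \eqref{3.3} with $f_0=0$. The solution $\mathcal P-r$ is retarded, so $\Lambda\mathcal P-\mathcal P_s=-r_s$ is sufficiently smooth on $\overline I$. Lemma \ref{lem3} gives $w$ such that $\mathcal P+w$ solves \eqref{3.5}. By Lemma \ref{lem2} this sum does not depend on $n$.

In $\Delta$ the solution is $\mathcal P-r+G*w(\cdot,0)$. By Lemma \ref{lem1}(1), the $j$th $t$-derivative of the last term is $O((\theta+\mu)^{-1/6-j})$ near $A$. Its $s$-derivatives are bounded by using \eqref{2.1} and interpolation. This proves the table.

The remainders vanish on the walls, where the leading terms have nonzero normal derivatives. So $\zeta_1>0$ near $A$ and $\zeta_B>0$ near $B$, in $\Sigma\cup I$. Apply Lemma \ref{lem2} to $-\zeta_1$ and $-\zeta_B$, and then Hopf's lemma.
\end{proof}

\subsection{The potential and its convexity}

We seek $Y$ with $Y_{ttt}+Y_t=\zeta$, where
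\[
\zeta=\zeta_A+\alpha_B\zeta_B,\qquad \zeta_A=\zeta_2+\alpha_1\zeta_1 ,
\]
and $\alpha_1,\alpha_B$ are constants. Let $j,j_A,j_B$ be the $t$-derivatives of $\zeta,\zeta_A,\zeta_B$ on the face. As $s\to0$, $Kj_A=O(s^{-3/4})$ and $Kj_B=O(s^{-3/2})$. Define
\begin{gather}
Y=\int_0^t\big(1-\cos(t-\tau)\big)\zeta(\tau,s)\,d\tau+f_1(s)+f_2(s)\cos t\quad\text{in }\Sigma,\label{3.8}\\
f_1=\int_0^s\Big(\int_{s'}^\infty Kj\Big)ds',\qquad f_2=-q\int_0^sq^{-2}\Big(\int_{s'}^\infty Kjq\Big)ds' .\notag
\end{gather}
Then $f_1''=-Kj$ and $f_2''-Kf_2=Kj$, while $\cL$ maps the integral in \eqref{3.8} to $Kj(1-\cos t)$. Hence $\cL Y=0$, $Y_{ttt}+Y_t=\zeta$, and $Y_t=0$ on the face. All $t$-derivatives of $Y$ are continuous up to $I$, so by \eqref{2.1} $Y$ is smooth up to $I$.

\begin{lemma}\label{lem5}
The constants can be chosen so that $Y$ solves \eqref{3.5}. For this choice $\alpha_B>0$, $\zeta_A\ge0$ on $I$, and $Y_t,Y_s,Y_{tt}$ tend to zero at $B$.
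\end{lemma}

\begin{proof}
\textbf{Step I. The matching conditions.} Put $W=Y_{tt}+Y=\int_0^t\zeta\,d\tau+f_1$ and $f=f_1+f_2$. We have $f''=Kf_2$. Two integrations by parts, using $q_{ss}=Kq$, give
\[
f'(0)=-\int_0^\infty Kf_2\,ds=\int_0^\infty Kj(1-q)\,ds .
\]
Near $B$ we have $Y_{tt}=O(\varrho^{1/3})$ and $Y_t=O(\varrho^{4/3})$. We also have
\begin{align}\label{3.9}
Y_s=f'(0)+O(\varrho^{5/3}),\qquad Y_{ts}=O(\varrho^{2/3}),\qquad W_s=O(\varrho^{-1/3}).
\end{align}
For $s\ge t^{2/3}$ this follows by differentiating \eqref{3.8}. For smaller $s$, integrate $\pa_s^2=-K\pa_t^2$ from $s=t^{2/3}$. When $\alpha_B=0$, the same argument gives $W_s=f_1'(0)+O(\varrho^{1/6})$.

The defect $\Lambda Y-Y_s$ on $I$ is annihilated by $\pa_t^3+\pa_t$, because $\zeta$ solves \eqref{3.5}. By \eqref{3.9}, as $t\to0$ the defect tends to $-f'(0)$ and its derivative tends to zero. So
\[
\Lambda Y-Y_s=d_1+d_2\cos t,\qquad d_1+d_2=-f'(0),\qquad d_1=\Lambda W-W_s .
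\]
The number $d_1$ is linear in $\zeta$. For $\zeta=\zeta_A$, letting $t\to0$ gives $d_1=-\int_0^\infty Kj_A$. For $\zeta=\zeta_B$, the integral $\int_0^{\theta_0}W_s\,dt$ is independent of $s$, since $W_t=0$ on both walls. It vanishes at infinity, and hence also at $s=0$ by \eqref{3.9}. In this case $d_1$ equals
\[
m_1:=\frac1{\theta_0}\int_0^{\theta_0}\Lambda W\,dt=\frac1{\theta_0}\int_0^{\theta_0}\zeta_B(t,0)L_1(\theta_0-t)\,dt>0 .
\]
Put $m_2=\int_0^\infty Kj_B(1-q)\,ds>0$. The defect vanishes if and only if
\begin{align}\label{3.10}
\alpha_Bm_1=\int_0^\infty Kj_A\,ds,\qquad \int_0^\infty Kj_A\,\varpi\,ds=0,\qquad \varpi:=m_2+m_1(1-q).
\end{align}
Since $\pa_t\zeta_1>0$ on the face, the second equation determines $\alpha_1$. The first then determines $\alpha_B$. Now $f'(0)=0$, which gives the limits at $B$ in $\overline\Sigma$. By Holmgren's theorem $j_A\not\equiv0$, so \eqref{3.10} shows that $j_A$ takes both signs.

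\textbf{Step II. The sign of $\zeta_A$ on $I$.} By \eqref{3.7} and Lemma \ref{lem4}, $\zeta_A$ changes sign exactly once on each small arc $\varrho=\text{const}$ around $A$ in $\Sigma$. It is negative next to the axis and positive next to $I$. So all points near $A$ where $\zeta_A<0$ lie in one component $\mathcal N$ of $\{\zeta_A<0\}\subset\Sigma\cup I$.

Suppose that $\mathcal N$ meets $I$. Then a simple arc in $\mathcal N\cap\Sigma$ joins the axis to a point $(t_1,0)\in\mathcal N$. It cuts off from $\Sigma$ an unbounded part, which borders the face and stays away from $A$. Let $\mathcal E$ be the union of the components of $\{\zeta_A>0\}$ in that part. It contains exactly those points of $I$ where $t<t_1$ and $\zeta_A>0$. By Lemma \ref{lem2}, $\mathcal E$ is empty. Thus $j_A\le0$, contrary to Step I.

So $\mathcal N$ does not meet $I$. Apply Lemma \ref{lem2} to $-\zeta_A$ and all the other components of $\{\zeta_A<0\}$. We get $\{\zeta_A<0\}=\mathcal N$, and in particular $\zeta_A\ge0$ on $I$.

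\textbf{Step III. The sign of $\alpha_B$.} If $j_A(s_1)<0$, an arc in $\mathcal N$ joins $(0,s_1)$ to the axis. Lemma \ref{lem2} gives $\zeta_A\le0$ above this arc, so $j_A\le0$ for $s>s_1$. Hence there is $s_*$ with $j_A\ge0$ for $s<s_*$ and $j_A\le0$ for $s>s_*$. As $\varpi$ is positive and strictly increasing, \eqref{3.10} yields
\[
\varpi(s_*)\,m_1\alpha_B=\int_0^\infty Kj_A\big(\varpi(s_*)-\varpi\big)\,ds>0 .\qedhere
\]
\end{proof}

Extend $Y$ to $\Delta$. Its trace is $C^2$ near $t=0$ and vanishes there together with two derivatives. By Lemma \ref{lem1}, $Y$ is $C^2$ up to $a=0$ for $\mu>0$, with all these derivatives zero on $a=0$. Also $Y_t,Y_{tt}\to0$ at $B$ in $\Delta$. Integrating \eqref{2.1} in $s$ from $a=0$ gives $Y_s\to0$ there as well.

By Lemma \ref{lem5}, the trace of $\zeta$ is nonnegative, and it is positive near $t=0$. Hence
\[
q(N_{tt}+N)=\zeta=G*\zeta(\cdot,0)\ge0\quad\text{in }\Delta,
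\]
with strict inequality near $a=0$. This is the convexity we need. Multiply it by $\sin a$ and integrate in $t$ from $a=0$. We obtain, for $0<a<b\le\theta_0$,
\begin{align}\label{3.11}
N_t>N\cot a,\qquad\text{and hence}\quad N>0 .
\end{align}

\subsection{The signs of the characteristic derivatives}

\begin{lemma}\label{lem6}
We have $U,V>0$ for $0<a<b\le\theta_0$, and $\psi_s>0$ on $I$.
\end{lemma}

\begin{proof}
Fix $b$. A hat marks a value at $(\hat a,b)$ with $0\le\hat a\le a$. Since $\theta-\mu$ is constant on this characteristic, $\hat\theta+\hat\omega-\theta$ is the angle $\phi$ of \eqref{H3}. Integrating \eqref{2.8} and \eqref{2.6} from $a=0$ gives
\[
S=\int_0^a\hat R\cos\phi\,d\hat a,\qquad N=\int_0^a\hat R\sin\phi\,d\hat a,\qquad V=\frac{q\beta}{F}\int_0^a\hat\Xi\hat R\,d\hat a .
\]
By \eqref{2.3} and \eqref{2.7}, the identity $\psi_a=\psi_t-\psi_b$ reads $R\sin\omega=N_t-S+V/(q\beta)$. Let $h(a)=\min\{\cot a,\cot\omega(\theta_0/2)\}$. Then
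\begin{align}\label{3.12}
R\sin\omega=(N_t-hN)+\int_0^a\Big(h\sin\phi-\cos\phi+\frac{\hat\Xi}{F}\Big)\hat R\,d\hat a .
\end{align}
The first term on the right is positive by \eqref{3.11}. If $h=\cot a$, the kernel is nonnegative by \eqref{H3}, because $a\le\theta_0-2\mu$. Otherwise it is nonnegative because $\phi\ge\omega(\theta_0/2)$. It is also bounded when $a$ stays away from $b$. The Neumann series for the Volterra equation \eqref{3.12} now gives $R>0$. Hence $U,V>0$.

To reach a point $(t_1,0)\in I$ we use the minimum principle of \cite{HL}. Take a small $\eps>0$ and consider the triangle $\{a\le t_1\le b,\ 0<\mu\le\eps\}$. In the direction of decreasing $\mu$, system \eqref{2.6} reads
\[
V_a=g(U-V),\qquad -U_b=g(V-U).
\]
It is cooperative, and equal constants solve it. So the positive minimum of $U$ and $V$ on the side $\mu=\eps$ is a lower bound in the whole triangle. Since $\psi_s=\rho^2(U+V)$, we get $\psi_s(t_1,0)>0$.
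\end{proof}

\section{Solutions in the physical plane}\label{s4}

\subsection{Inversion}

\textbf{Step I. The boundary.} We already know that $N=0$ on the face, that $(x,y)=P$ on $a=0$, and that $(x,y)\to P$ at $B$. On the axis $\zeta=0$, so $\pa_s^2Y_t=KY_t$. Every decaying solution of this equation is a multiple of $q$, so $N$ is constant on the axis. As $s\to\infty$, \eqref{3.8} gives
\[
Y=\text{const}+\ell q\cos t+O(q^{3/2})
\]
for some $\ell$, and the expansion may be differentiated. Therefore $(x,y)\to(1-\ell)P$ and $\psi_t\to0$.

By \eqref{2.3}, $\psi$ is constant on each wall and on $a=0$. The three constants agree, because $\psi_t\to0$ at infinity and $\psi_t=\rho Y_{tt}-Y_s$ is bounded near $B$. We take them to be zero. Then $\psi\to0$ at $B$ and as $s\to\infty$.

Near $A$, Lemma \ref{lem4} gives $(\pa_t^3+\pa_t)(Y-\eta_\theta)=O_*(\varrho^{-3})$. Integrating in $t$ from a line $\theta=\text{const}>0$, we find $Y=\eta_\theta+O_*(\varrho^{-1/3})$. By \eqref{2.2}, \eqref{2.3} and \eqref{3.7},
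\begin{align}\label{4.1}
x=(\gamma+1)^{1/3}\frac{\eta^2-\sigma}{D^3}+O_*(\varrho^{-1}),\qquad y,\ \psi=\frac{2\eta}{D^3}+O_*(\varrho^{-4/3}).
\end{align}
Here $D\simeq\varrho^{2/3}$ and $\eta/D^3\simeq\theta\varrho^{-8/3}$. The remainder for $\psi$ vanishes on the axis, so $\psi\simeq\theta\varrho^{-8/3}$.

By Lemma \ref{lem6}, $\psi>0$ in $\Delta\cup I$. In $\Sigma$ it solves the elliptic equation
\[
(\rho^{-2}\psi_s)_s+(1-M^2)\psi_{tt}=0 .
\]
So $\psi>0$ in $\Sigma$. By Hopf's lemma, $\psi_t>0$ on the face and $\psi_t<0$ on the axis. On the face $S_s=\varphi_s/q<0$, and $S$ runs from $0$ to $-\ell$. Thus $\ell>0$.

We now replace $Y$ by $Y/\ell$. Then the face is mapped monotonically onto $OP$, and the axis onto the negative $x$-axis. In particular $y=0$ on the axis, and \eqref{4.1} gives \eqref{2.9} with $C_*=1/\ell$. So $Y$ solves Problem \ref{p1}. On $b=\theta_0$ we have $\theta+\omega=\mu+\omega\in(0,\pi/2)$. By \eqref{2.8}, the image $\Gamma$ of this side is a characteristic along which $x$ and $y$ increase from $P$ to infinity.

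\textbf{Step II. The Jacobian.} By Lemma \ref{lem6} and Step I, $J>0$ in $\Delta\cup I$, on the walls, and on the open side $b=\theta_0$. By \eqref{2.4} it remains to exclude critical points of $\psi$ in $\Sigma$.

Consider a level set $\{\psi=C\}$ with $C>0$. It stays away from $B$, from the side $a=0$ and from $s=\infty$, and it does not meet the walls. It meets $b=\theta_0$ exactly once, transversally. Near $A$ it lies in a cusp $\theta\lesssim\varrho^{8/3}$, where $\psi_\theta>0$, so there it is a single arc ending at $A$.

Critical points in $\Sigma$ are isolated, and at least four level arcs leave each of them. The level set is thus a finite graph with exactly two ends. It has no cycle, since $\psi$ has no local extremum in $\Omega$. A finite forest with two ends has no branch point. Hence $J>0$ in $\Sigma$.

\textbf{Step III. Global injectivity.} Add to $\overline\Omega$ a point at $s=\infty$, and shrink the side $a=0$ to a point. This gives a closed disc, which \eqref{2.2} maps continuously into the Riemann sphere, with $A\mapsto\infty$. By Step I its boundary goes homeomorphically onto the Jordan curve $\pa\mathcal D\cup\{\infty\}$.

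Since $J>0$, the number of preimages equals the degree. It is therefore constant on each side of this curve, and the two values differ by one. On the side containing the lower half-plane it is zero, because $y$ is bounded below by \eqref{2.9}. So every point of $\mathcal D$ has exactly one preimage. The map is open, so no point of $\Omega$ goes to $\pa\mathcal D$. Thus \eqref{2.2} is a diffeomorphism of $\Omega$ onto $\mathcal D$, and its inverse is smooth up to $\pa\mathcal D\setminus\{O,P\}$.

\subsection{Properties of the flow}

The inverse map solves \eqref{1.1}, and Step I gives part (1) of Theorem \ref{thm0}. The sonic curve is the image of $I$, and the supersonic region is the image of $\Delta$. Every characteristic $b=\text{const}<\theta_0$ runs from $P$ to the sonic curve, whereas $\Gamma$ does not meet that curve again. This is part (2).

By \eqref{2.9}, $|x|+y^{4/5}\simeq D^{-2}$ near $A$, while $q-1=O(D)$ and $\theta=O(D^{3/2})$. This gives the decay rates. Setting $\sigma=0$ in \eqref{2.9} gives
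\[
\frac{x}{y^{4/5}}\to\lambda=2^{-4/5}(\gamma+1)^{1/3}C_*^{1/5}
\]
on the sonic curve. Setting $\sigma=-\eta^2/4$ gives the limit $\frac54(\frac43)^{3/5}\lambda$ on $\Gamma$. This is part (3).

It remains to prove uniqueness. Let $Y^1$ and $Y^2$ solve Problem \ref{p1} with constants $C_1\le C_2$. Put $Z=Y^1/C_1-Y^2/C_2$ and $z=Z_t$. The function $z$ vanishes on $a=0$, so it is retarded and solves \eqref{3.5}. It also vanishes on the face, at $B$ and at infinity. From \eqref{2.2},
\[
Y_t^i=q(y^i\cos\theta-x^i\sin\theta)-q\sin t .
\]
Hence $z\le0$ on the axis. By \eqref{2.9}, for each $\eps>0$ we also have $z\le\eps\zeta_1$ near $A$. Lemma \ref{lem2}, applied to $z-\eps\zeta_1$, gives $z\le0$ in $\Sigma$. So $Z_{ss}=-Kz_t\ge0$ on the face.

On the face, $Z_s$ tends to zero both as $s\to0$ and as $s\to\infty$. Therefore $z_t=0$ there, and Hopf's lemma gives $z\equiv0$. The values on the axis then show that $C_1=C_2$. Finally, $Z$ is an affine function of $s$ with $Z_s\to0$, so it is constant. This proves Theorem \ref{thm1} and, with Lemma \ref{lem0}, Theorem \ref{thm0}.

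\end{document}
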